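\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ein}{ein}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\re}{Re}
\newcommand{\gb}{\bar g}
\newcommand{\gt}{\widetilde g}
\newcommand{\zt}{\widetilde z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\br}[1]{\langle #1\rangle}

\begin{document}

\title{Convergence of Lorentzian Regge calculus\\ for the Einstein evolution problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
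\maketitle

\begin{abstract}
We prove that four-dimensional Lorentzian Regge calculus gives a stable and convergent time-stepping method for the nonlinear vacuum Einstein equations. We work on the Kuhn triangulation of $\mathbb T^3\times[0,T]$ with mesh size $h$. The lengths of four edges per vertex are fixed by a gauge condition of lapse-and-shift type, and Regge's equations are imposed without modification at the other eleven. We assume that the spatial triangulation is strictly Delaunay and that the time step obeys a Courant condition. Starting from prepared initial data, the discrete solution then exists on the whole time interval of a given smooth solution and approximates its edge lengths to second order. The solution need not be analytic or symmetric, and its curvature need not be small. The proof identifies the kinetic term of the linearized Regge action with a mixed volume of the Voronoi cell. An explicit example shows that the Delaunay hypothesis cannot be dropped.
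\end{abstract}

\section{Introduction}\label{sec:intro}

Regge calculus~\cite{regge} replaces a spacetime by a complex of flat four-simplices. It replaces the vacuum Einstein equations by the requirement that the action $\sum_S\Theta_S|S|$ be stationary with respect to the edge lengths, where $\Theta_S$ is the angle defect along a triangle $S$ and $|S|$ is its area. In finite element language, this is the Galerkin method on the lowest-order Regge space for the distributional Einstein tensor, which Gawlik and Neunteufel~\cite{gn} analyzed in Riemannian signature.

This paper studies the method in the setting for which it was invented: Lorentzian signature, smooth initial data, and evolution in time. We ask two questions. (1) Are the Regge equations stable as evolution equations? (2) Do their solutions exist, and converge, on a time interval independent of the mesh? As is customary in computations~\cite{sorkin,parallel,gentlemiller}, we fix the coordinate freedom by prescribing four lengths per vertex and omitting the four corresponding equations.

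Our main result, Theorem~\ref{thm:conv}, answers both questions affirmatively on the Kuhn triangulation of $\mathbb T^3\times[0,T]$. Let $g=-N^2dt^2+\gamma_t$ be a smooth vacuum metric, and suppose that the spatial triangulation is strictly Delaunay for each value of $\gamma_t$. For a sufficiently small Courant number, the scheme of Definition~\ref{def:scheme} has a locally unique solution up to time $T$. Its squared edge lengths, divided by $h^2$, differ from those of $g$ by $O(h^2)$ in the maximum norm. Metrics with a small shift are also allowed. In the opposite direction, Proposition~\ref{prop:unstable} exhibits flat metrics arbitrarily close to the Delaunay region for which the linearized equations have solutions growing like $e^{ct/h}$, however small the Courant number.

\paragraph{Earlier work.}
Most rigorous results concern consistency. Cheeger, M\"uller, and Schrader~\cite{cms} proved that the Regge action converges. The distributional Einstein and Riemann tensors of interpolants of a given Riemannian metric were shown to converge in~\cite{gn,gnsw}. The linearized theory was studied by Ro\v cek and Williams~\cite{rocek}, Barrett~\cite{barrett}, Christiansen~\cite{christiansen}, and H\"ohn~\cite{hoehn}. Washburn and Allahyarov~\cite{wa} recently studied gravitons on the Lorentzian Kuhn lattice.

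The computational evidence is mixed. The individual Regge equations are not pointwise consistent with Einstein's equations, although suitable averages are~\cite{brewin,miller}. Second-order convergence was nevertheless observed for the Kasner spacetime~\cite{gentlemiller,brewingentle}, while Li~\cite{li} observed instabilities in the linearized equations. We know of no published convergence theorem for the nonlinear evolution problem.

\paragraph{Strategy of the proof.}
The first difficulty is that the kinetic and potential parts of the action are both indefinite. We show that on a flat background the kinetic part is a sum over vertices of mixed volumes of Voronoi cells. By Minkowski's quadratic inequality it has exactly one negative direction per vertex. The potential part has at most one, and the discrete constraints remove both. Every wave that is not a displacement of the vertices therefore has positive energy.

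The second difficulty is that curvature breaks the invariance of the action under vertex displacements~\cite{bahr}. Errors then circulate among the omitted equations, the physical waves, and the gauge. We position each new vertex by its distances from four \emph{timelike} separated points. Gauge modes then never resonate with physical waves, and the energy estimate closes. Once linear stability is known, the nonlinear problem is handled with a high-order approximate solution.

\paragraph{Further comments.}
Several ideas are borrowed. The bracket in Section~\ref{sec:hessian} is Brion's evaluation map from the theory of polytopes~\cite{brion}. A link between the four-dimensional Regge Hessian and cospherical vertices was found in~\cite{dks}. Signatures of related kinetic and potential forms were studied in~\cite{hmw} and~\cite{is}. The separation of gauge and physical characteristics is inspired by Kov\'acs and Reall~\cite{kr}. We use symmetrizers in the manner of Kreiss~\cite{kreiss} and of Lax and Nirenberg~\cite{ln}, and the nonlinear argument is Strang's~\cite{strang}.

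The theorem has three limitations. The mesh is a lattice. The four omitted equations are shown to hold approximately, not exactly. The initial lengths must include higher-order corrections, which are computed locally from the jet of $g$ at $t=0$.

\paragraph{Outline.}
Section~\ref{sec:regge} defines the scheme and linearizes it. Section~\ref{sec:flat} analyzes waves on a flat background. Section~\ref{sec:convergence} proves stability and convergence, and Section~\ref{sec:example} gives the unstable example.

\section{The Regge equations and their linearization}\label{sec:regge}

The Kuhn triangulation of $\R^d$ has the simplices with vertices $y,\ y+e_{\pi(1)},\ \dots,\ y+e_{\pi(1)}+\dots+e_{\pi(d)}$, where $y\in\Z^d$ and $\pi$ is a permutation. We take $d=4$, use coordinates $x=(x_1,x_2,x_3,t)$, scale by $h$ with $1/h\in\mathbb N$, and pass to $\mathbb T^3\times\R$, where $\mathbb T^3=\R^3/\Z^3$. \emph{Slice} $n$ is the set $t=nh$, and \emph{slab} $n$ lies between slices $n$ and $n+1$.

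Fifteen edges \emph{start} at each vertex $x$, namely $[x,x+ha]$ with $0\ne a\in\{0,1\}^4$. Seven are horizontal, one is vertical, and we call the other seven diagonals. We write $z_a(x)$ for the signed squared length of this edge divided by $h^2$. The edge function $z$ determines a piecewise constant Regge metric $g_h$.

For a symmetric tensor $\sigma$, let $\iota\sigma=(\sigma(a,a))_a\in\R^{15}$. Thus $\iota^Tw=\sum_aw_a\,a\otimes a$. A smooth $\R^{15}$-valued function defines an edge function by sampling at midpoints, and $z^\sigma$ denotes the edge function obtained in this way from $\iota\sigma$.

Call a constant metric $\gb$ \emph{regular} if it is nondegenerate on every triangle and tetrahedron of the mesh. For lengths close to those of such a metric, $\Theta_S$ is the angle or rapidity of the holonomy around $S$. Its sign is chosen so that it is the total Gaussian curvature of the cone normal to $S$. With lengths measured in units of $h$, the \emph{Regge equation} at an edge $e$ is
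\begin{equation}\label{regge}
E_e(z):=\sum_{S\supset e}\Theta_S\,\frac{\partial|S|}{\partial z_e}=0 .
\end{equation}
The map $E$ is smooth, and by the Schl\"afli identity it is the gradient of the action~\cite{regge,sorkin}. Its derivative is therefore symmetric.

Fix $0<\varepsilon<1$, and put $v_0=e_4$ and $v_i=e_4+\varepsilon e_i$ for $i=1,2,3$. Define
\begin{align*}
(Bz)_0(x)&=z_{e_4}(x),\\
(Bz)_i(x)&=(1-\varepsilon)z_{e_4}(x)+\varepsilon z_{e_4+e_i}(x-he_i)-\varepsilon(1-\varepsilon)z_{e_i}(x-he_i).
\end{align*}
By Stewart's theorem, $h^2(Bz)_\alpha(x)$ is the signed squared $g_h$-length of the segment with vector $hv_\alpha$ that ends at $x+he_4$. Prescribing $Bz$ is a discrete version of prescribing $g_{tt}$ and $2g_{ti}+\varepsilon g_{ii}$. Once a slice is known, it fixes the lengths of the edges that start there with directions in
\[
\mathcal O=\{e_4,\ e_4+e_1,\ e_4+e_2,\ e_4+e_3\}.
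\]
Let $P$ be the projection of $\R^{15}$ onto the other eleven components.

\begin{definition}\label{def:scheme}
Given gauge data $F$ and the lengths of the edges in $\{0\le t\le h\}$, the \emph{Regge evolution scheme} is
\begin{equation}\label{scheme}
PE(z)=0,\qquad Bz=F\qquad\text{at the vertices of slices } n=1,2,\dots .
\end{equation}
\end{definition}

Step $n$ consists of fifteen equations per vertex for the eight edges that cross slab $n$ and the seven edges in slice $n+1$.

\subsection{The Hessian at a flat metric}\label{sec:hessian}

Take $h=1$, and let $H_{\gb}=E'(z^{\gb})$. Displacing the vertices by a covector field $\xi$ changes $z$ at the rate
\[
(D\xi)_a(x)=2\big(\xi(x+a)-\xi(x)\big)(a).
\]
Displacements preserve flatness, so $H_{\gb}D=0$. We call $D\xi$ a \emph{gauge mode}.

Let $\lambda_v$ be the hat functions of the Kuhn triangulation of $\R^d$. On each simplex $T$ they are affine, and we view them as linear forms $\lambda_v^T$ on $\R^{d+1}$. For a homogeneous polynomial $\Phi$ in finitely many hat functions, set
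\[
\br{\Phi}=\sum_T\frac{\Phi^T}{\prod_{v\in T}\lambda_v^T}.
\]
All simplices have the same volume, so the poles of adjacent simplices cancel in pairs. Hence $\br\Phi$ is a homogeneous polynomial. It is a number if $\Phi$ has degree $d+1$, and zero if $\Phi$ has degree $d$. In particular,
\begin{equation}\label{affine}
\br{\ell\,\Phi}=0\qquad\text{if }\deg\Phi=d\text{ and }\ell=\textstyle\sum_v\ell(v)\lambda_v\text{ is affine}.
\end{equation}
For an edge function $u$, put $q_u=\sum_{[v,w]}u_{[v,w]}\lambda_v\lambda_w$. Put also $\omega_{\gb}=\frac12\sum_v\gb(v,v)\lambda_v$.

\begin{proposition}\label{prop:hessian}
For a regular metric $\gb$ on $\R^4$,
\[
(H_{\gb}u)_{[v,w]}=c_{\gb}\,\br{q_u\,\omega_{\gb}\,\lambda_v\lambda_w},\qquad c_{\gb}=-\frac{\sgn\det\gb}{4|\det\gb|^{1/2}}.
\]
In particular $H_{\gb}/c_{\gb}$ depends linearly on $\gb$.
\end{proposition}

\begin{proof}
We identify $u$ with the piecewise constant tensor it defines. Suppose first that $\gb$ is Riemannian, and let $\theta_S$ be the variation of $\Theta_S$ for $S=[v,w,p]$.

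The simplices around $S$ cut the normal plane into sectors $\varphi_l<\varphi<\varphi_{l+1}$. Let $a=(\cos\varphi,\sin\varphi)$, and choose the axes so that $y=(1,0)$ is parallel to no boundary ray. The angle of a sector varies by the increment of $\frac12u(a,a^\perp)$ across it. Moreover,
\[
u(a,a)\cot\varphi-u(a,a^\perp)=u(y,y)\cot\varphi+u(y,y^\perp),
\]
since both sides equal $u(a,y)/\sin\varphi$. As $u(a,a)$ is continuous in $\varphi$, we obtain
\[
2\theta_S=\sum_l u_l(y,y)(\cot\varphi_{l+1}-\cot\varphi_l).
\]
If $\lambda_l,\lambda_{l+1}$ are the barycentric coordinates of the two vertices off $S$, then
\[
(\cot\varphi_{l+1}-\cot\varphi_l)\,d\lambda_l(y)\,d\lambda_{l+1}(y)=2|S|\,|\det\gb|^{-1/2}.
\]
At the point $(y,0)\in\R^5$ the polynomial $q_u^T$ equals $-u|_T(y,y)$. Therefore
\begin{equation}\label{defect}
\theta_S=-|S|\,|\det\gb|^{-1/2}\br{q_u\lambda_v\lambda_w\lambda_p}.
\end{equation}
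Heron's formula gives $\partial|S|/\partial z_{[v,w]}=\gb(p-v,p-w)/(8|S|)$. The function $\sum_p\gb(p-v,p-w)\lambda_p$ differs from $2\omega_{\gb}$ by an affine function, so summing over $p$ and using~\eqref{affine} proves the claim.

In any signature, the linearized curvature density of the normal plane is
\[
-\tfrac12\sgn(\det\gb_\perp)\,|\det\gb_\perp|^{-1/2}\big(\partial_2^2u_{11}-2\partial_1\partial_2u_{12}+\partial_1^2u_{22}\big).
\]
Comparison with a Riemannian metric having the same normal plane shows that~\eqref{defect} holds with the extra factor $\sgn\det\gb_\perp$. Heron's formula acquires the factor $\sgn\det(\gb|_S)$. The product of the two factors is $\sgn\det\gb$.
\end{proof}

The same computation in dimension three shows that the linearized defect along an edge $[v,w]$ is a nonzero multiple of $\br{q_u\lambda_v\lambda_w}$.

\subsection{Slowly varying metrics}

Let $H_{\gb}(\zeta)$, $D(\zeta)$, and $B(\zeta)$ be the matrices by which these operators act on modes $e^{i\zeta\cdot x/h}$. Then $H_{\gb}(-\zeta)^T=H_{\gb}(\zeta)$, and this matrix is Hermitian for real $\zeta$. Put $Q_{\gb}=H_{\gb}(0)$ and $\iota(\zeta)\sigma=(e^{i\zeta\cdot a/2}\sigma(a,a))_a$. With $G$ the Einstein tensor, put
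\[
\mathcal G(g)=-\tfrac12|\det g|^{1/2}G^{\mu\nu}(g),
\]
and let $\mathcal G'_{\gb}(\zeta)$ be the symbol of its linearization at $\gb$.

\begin{lemma}\label{lem:low}
As $\zeta\to0$,
\[
H_{\gb}(\zeta)\iota(\zeta)=O(|\zeta|^2),\qquad \iota(-\zeta)^TH_{\gb}(\zeta)\iota(\zeta)=\mathcal G'_{\gb}(\zeta)+O(|\zeta|^3).
\]
\end{lemma}

\begin{proof}
An affine tensor field $\sigma$ is the symmetrized gradient of a quadratic covector field. Hence $z^\sigma$ is a gauge mode, which proves the first statement.

For the second, suppose that $\gb$ is Riemannian, and let $\ein$ be the linearized Einstein operator. By~\cite[Proposition 3.3 and Lemma 3.9]{gn}, the linearized defects of a piecewise constant $u$ satisfy
\[
\sum_S\theta_S\int_S\Tr(\sigma'|_S)=-\int \gb(u,\ein\sigma')
\]
for every smooth, compactly supported $\sigma'$. Take $u=z^\sigma$ with $\sigma$ smooth. Then $\theta_S=O(h^2)$, and the variation of $|S|$ in the direction $z^{\sigma'}$ is $\frac12\int_S\Tr(\sigma'|_S)+O(h^3)$. Hence
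\[
h^2\sum_e z^{\sigma'}_e(H_{\gb}z^\sigma)_e\longrightarrow-\tfrac12\int\gb(\ein\sigma,\sigma'),
\]
which identifies the quadratic term.

After division by $c_{\gb}$, both sides of this identification are linear in $\gb$. Indeed, $(\det g)G^{\mu\nu}$ is a constant multiple of $\epsilon^{\mu\alpha\beta\gamma}\epsilon^{\nu\alpha'\beta'\gamma'}g_{\alpha\alpha'}R_{\beta\gamma\beta'\gamma'}$. The statement therefore holds in every signature.
\end{proof}

In the next two lemmas, $g$ is a smooth metric with regular values, not necessarily a vacuum metric, and $w$ is a smooth $\R^{15}$-valued function.

\begin{lemma}\label{lem:expansion}
The edge function $h^{-2}E(z^g+h^2w)$ samples a smooth function of $(x,h)$, which depends smoothly on any parameters in $g$ and $w$. It equals
\[
Q_{g(x)}w+\mathcal R(g)+O(h^2),
\]
where $\mathcal R$ is a nonlinear differential operator with $\iota^T\mathcal R(g)=\mathcal G(g)$.
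\end{lemma}

\begin{proof}
The lengths $z^g$ differ from the scaled squared geodesic distances by $h^2$ times a smooth function. Use normal coordinates at the midpoint $x$ of an edge, magnified by $1/h$. The metric becomes $\gb+h^2\sigma+O(h^3)$, with $\gb=g(x)$ and $\sigma$ quadratic. The nearby vertices lie within $O(h)$ of their lattice positions.

The given lengths thus differ from those of a flat configuration by $h^2(z^\sigma+w(x)+w')+O(h^3)$, where $w'\in\R^{15}$ depends on the jet of $g$ at $x$. So the leading term is $Q_{\gb}w+\mathcal R(g)$ with $\mathcal R(g)=H_{\gb}z^\sigma+Q_{\gb}w'$. Lemma~\ref{lem:low} gives $\iota^TQ_{\gb}=0$ and $\iota^T\mathcal R(g)=\mathcal G(g)$. The triangulation is centrally symmetric about every edge midpoint, so the expansion is even in $h$.
\end{proof}

The next lemma quantifies the loss of gauge invariance on a curved background.

\begin{lemma}\label{lem:bianchi}
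Let $H=E'(z^g+h^2w)$. There is an operator $\widehat D=D+hD_1$, where $D_1$ has a fixed finite stencil and smooth coefficients, such that
\[
|(H\widehat D\xi)(x)|\le Ch^2\Big(h|\xi(x)|+\max_{|y-x|\le Ch}|\xi(y)-\xi(x)|\Big).
\]
\end{lemma}

\begin{proof}
Let $\widehat D\xi$ be the variation of the scaled squared geodesic distances when the vertices move with velocity $h\xi^\sharp$. By the first variation formula it has the stated form.

Place the vertices near an edge at points $x+hY_j$, and evaluate $E$ on their geodesic distances. As in the preceding proof, the result is $h^2\Psi(h,x,Y)$ with $\Psi$ smooth. The displacement moves $x$ with velocity $h\xi^\sharp(x)$ and $Y_j$ with velocity $\xi^\sharp(x+hY_j)-\xi^\sharp(x)$. This proves the bound when $H$ is evaluated at the geodesic lengths. Evaluating it at $z^g+h^2w$ changes its entries by $O(h^2)$, which preserves the bound.
\end{proof}

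\section{Waves on a flat background}\label{sec:flat}

In this section $h=1$ and $\gb=-N^2dt^2+\gamma$, with $N>0$ and $\gamma$ a constant Riemannian metric on $\R^3$. Setting $x_0=0$, we can write uniquely
\[
\gamma=\sum_{0\le i<j\le3}p_{ij}\,(dx_i-dx_j)^2 .
\]

\begin{definition}
The metric $\gamma$ is \emph{Delaunay} if all six numbers $p_{ij}$ are positive. Equivalently, the vectors $e_1$, $e_2$, $e_3$, and $-e_1-e_2-e_3$ make pairwise obtuse angles.
\end{definition}

We write $\mu_i$, $i\in\Z^3$, for the three-dimensional hat functions. On the star of the origin,
\begin{equation}\label{zonotope}
\omega_\gamma=\tfrac12\sum_{0\le i<j\le3}p_{ij}|x_i-x_j| .
\end{equation}
Thus $\gamma$ is Delaunay exactly when $\omega_\gamma$ is strictly convex across every face, that is, when the Kuhn triangulation is the unique Delaunay triangulation of $\Z^3$. In that case~\eqref{zonotope} is the support function of the Voronoi cell, which is a simple polytope with fourteen facets.

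\subsection{Kinetic and potential energy}

Call an edge function $u$ \emph{temporal} if it vanishes on the vertical edges, and let $u^n$ be its restriction to slice $n$. If $j$ is a spatial neighbor of $i$, exactly one vertex $j'$ above $j$ forms a triangle with $(i,n)$ and $(i,n+1)$. Define
\[
b^n_{ij}=u_{[(i,n+1),j']}-u_{[(i,n),j']},\qquad b_i^n=\sum_jb^n_{ij}\mu_j .
\]
Then $b^n_{ij}+b^n_{ji}=u^{n+1}_{[i,j]}-u^n_{[i,j]}$. Subject to this relation, the $u^n$ and $b^n$ are arbitrary, and they determine $u$.

\begin{proposition}\label{prop:split}
If $u$ is temporal and finitely supported, then
\[
\br{q_u^2\,\omega_{\gb}}=-\sum_n\sum_i\br{\mu_i\,(b_i^n)^2\,\omega_\gamma}-N^2\sum_n\br{q_{u^n}^2},
\]
where the brackets on the right are three-dimensional.
\end{proposition}

\begin{proof}
The four-simplices above a spatial tetrahedron $K$ form a stack. Each contains one vertical edge, say from $(i,n)$ to $(i,n+1)$. Its barycentric coordinates are $\mu_j$ for $j\ne i$, together with $\lambda^-$ and $\lambda^+$ at the two ends of that edge, and $\lambda^-+\lambda^+=\mu_i$.

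On this simplex $q_u=q_-+\lambda^+b_i^n$, where $q_-$ is the restriction of $q_u$ to its floor. The restriction to its roof is $q_+=q_-+\mu_ib_i^n$. A direct computation gives
\[
\frac{\mu_i\,q_u^2}{\lambda^+\lambda^-}=\frac{q_-^2}{\lambda^+}+\frac{q_+^2}{\lambda^-}-\mu_i(b_i^n)^2 .
\]
The form $\lambda^-$ of one simplex is minus the form $\lambda^+$ of the next, so the first two terms telescope along the stack.

Up to an affine function, $\omega_{\gb}=\omega_\gamma-N^2\sum_n(t-n)_+$ on any bounded set, with a finite sum. Multiply the last identity by $\omega_\gamma/\prod_{j\in K}\mu_j$ and sum over all simplices. This gives the first term of the formula.

To treat $(t-n)_+$, sum only over the simplices above slice $n$. The telescoping leaves $q_{u^n}^2/(t-n)$. The terms $\mu_i(b_i^l)^2$ have degree three, so their brackets vanish. Hence $\br{q_u^2(t-n)_+}=\br{q_{u^n}^2}$.
\end{proof}

We now consider functions with spatial dependence $e^{ik\cdot x}$, where $k\in(\R/2\pi\Z)^3$. Then $u^n\in\C^7$, and $b^n$ is a vector in $\C^{14}$ indexed by the neighbors $j$ of the origin. We identify such a vector $b$ with $\sum_jb_j\mu_j$. Define Hermitian forms
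\[
m(b,b')=-\br{\mu_0\,b\,\overline{b'}\,\omega_\gamma},\qquad \kappa(u,u')=\sum_{0\ne a\in\{0,1\}^3}\br{q_u\mu_0\mu_a}\,\overline{u'_a}.
\]
We have $u^{n+1}-u^n=Ab^n$, where $A$ is the surjective map $(Ab)_a=b_a+e^{ik\cdot a}b_{-a}$.

Call $b$ \emph{linear} if $b_j$ is a linear function of $j$. A gauge mode with purely spatial $\xi$ is temporal and has $b_j^n=-2(\xi^{n+1}-\xi^n)(j)$. In particular, $A$ maps the linear vectors to three-dimensional gauge modes, injectively if $k\ne0$. We also use the vectors
\[
c_j=\gamma(j,j),\qquad d_j=e^{ik\cdot j}-1 .
\]
Note that $Ad=0$, and that the gauge mode with $\xi=e^{ik\cdot x}dt$ has $u^n=0$ and $b^n=-2d$.

\begin{lemma}\label{lem:kinetic}
Let $\gamma$ be Delaunay. The kernel of $m$ consists of the linear vectors. If $m(b,c)=0$ and $b$ is not linear, then $m(b,b)>0$. Furthermore, $m(c,d)>0$ for $k\ne0$, and
\begin{equation}\label{trace}
\kappa(Ab,Ac)=-2m(b,d)\qquad\text{for all }b .
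\end{equation}
\end{lemma}

\begin{proof}
Evaluated at a point $(y,0)$, the bracket $\br{\mu_0\,\cdot\,}$ is Brion's evaluation map for the normal fan of the Voronoi cell $V$. Hence $-m(b,b)$ is a positive multiple of the mixed volume $\operatorname{vol}(b,b,V)$, regarded as a quadratic form in the support numbers~\cite{brion}.

For a simple three-dimensional polytope, this form has exactly one positive eigenvalue, and its kernel consists of the translations. This is Minkowski's quadratic inequality with its case of equality; see~\cite[Section 7.3]{schneider} or~\cite{mcmullen}. The vector $c$ represents $2V$, so $m(c,c)<0$, and the first two statements follow.

The numbers $w_j=\br{\mu_0\mu_j\omega_\gamma^2}$ are positive multiples of the facet areas of $V$, and $w_j=w_{-j}$. Therefore $m(c,d)=2\sum_jw_j(1-\cos k\cdot j)$, which is positive for $k\neq0$.

Finally, let $f=\sum_le^{ik\cdot l}\mu_l$. We have $q_{Ac}=\sum_le^{ik\cdot l}\mu_l\sum_j\gamma(j-l,j-l)\mu_j$, and by~\eqref{affine} the inner sum may be replaced by $2\omega_\gamma$. Hence
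\[
\kappa(Ab,Ac)=2\br{\mu_0\,b\,\bar f\,\omega_\gamma}=2\br{\mu_0\,b\,(\bar f-1)\,\omega_\gamma}=-2m(b,d).\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:potential}
For $k=0$ we have $\kappa(u,u)=2|\sum_a(-1)^{a_1+a_2+a_3}u_a|^2$, and the kernel of $\kappa$ consists of the constant tensors. For $k\ne0$ the kernel consists of the gauge modes. If $\gamma$ is Delaunay and $\kappa(u,Ac)=0$, then $\kappa(u,u)\ge0$.
\end{lemma}

\begin{proof}
The edge $[0,a]$ with $a=e_1+e_2$ lies in four tetrahedra. Its link is the quadrilateral with vertices $e_1$, $a+e_3$, $e_2$, $-e_3$, in which opposite vertices sum to $a$. Using~\eqref{affine}, we find
\[
\br{\mu_0^2\mu_a\mu_j}=\br{\mu_0\mu_a^2\mu_j}=-1
\]
for each $j$ in the link, and then $\br{\mu_0^2\mu_a^2}=2$. Also $\br{\mu_0\mu_a\mu_j\mu_l}=1$ for each edge $[j,l]$ of the link.

For $k=0$, the form $\kappa$ annihilates the six-dimensional space of constant tensors and has a diagonal entry equal to $2$. This gives the stated formula.

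Let $k\ne0$. An element of the kernel has no linearized defects, so it equals $D\xi$ on the simply connected space $\R^3$. Here $\xi$ is unique up to a Killing field. Translations act unipotently on Killing fields, so $\xi$ can be chosen with spatial dependence $e^{ik\cdot x}$. Thus $\kappa$ has rank four, and its signature is constant on the connected set $k\neq0$.

The link above contains two edges of direction $e_2+e_3$, which differ by the translation $e_1+e_3$, and the same holds with $1$ and $2$ exchanged. At $k=(\frac\pi2,\frac\pi2,\frac\pi2)$ the contributions of each such pair cancel. So $\kappa$ is twice the identity on the three directions $e_i+e_j$, and it has at least three positive eigenvalues. By Lemma~\ref{lem:kinetic}, $\kappa(Ac,Ac)=-2m(c,d)<0$. Hence $\kappa$ has exactly one negative eigenvalue and is nonnegative on the orthogonal complement of $Ac$.
\end{proof}

\subsection{Normal modes}

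For temporal $u$, the equation $H_{\gb}u=0$ is equivalent to the system
\begin{align}
m(b^n,b')&=0&&\text{for all }b'\in\ker A,\label{eq1}\\
m(b^{n-1}-b^n,b')&=N^2\kappa(u^n,Ab')&&\text{for all }b',\label{eq2}\\
\kappa(u^{n+1},Ac)&=0.\label{eq3}
\end{align}
By Propositions~\ref{prop:hessian} and~\ref{prop:split}, equation~\eqref{eq1} results from varying the diagonals of slab $n$. Equation~\eqref{eq2} results from changing $(b^{n-1},u^n,b^n)$ by $(b',Ab',-b')$. These variations span all temporal variations.

To obtain the equation at the vertical edges of slab $n$, we may assume by locality that $u$ vanishes for large times. We test $H_{\gb}u$ with $D\xi$, where $\xi=e^{ik\cdot x}dt$ above slice $n$ and $\xi=0$ elsewhere. This shows that the vertical component of $H_{\gb}u$ is a nonzero multiple of
\[
m(b^n,b')-2\sum_{l>n}m(b^l,d)=m(b^n,b')-\kappa(u^{n+1},Ac)
\]
for some $b'\in\ker A$, where we used~\eqref{trace}. Together with~\eqref{eq1}, this gives~\eqref{eq3}.

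For Delaunay $\gamma$, let $\Lambda(\gamma)$ be the supremum of $\kappa(Ab,Ab)/m(b,b)$ over all $k$ and all $b$ that are not linear and satisfy $m(b,c)=0$. By Lemma~\ref{lem:kinetic}, it is finite and continuous in $\gamma$. Fix a continuous positive function $N_0(\gamma)$ such that, for $0<N<N_0(\gamma)$, the metric $\gb$ is regular and $N^2\Lambda(\gamma)<4$. The inequality $N<N_0(\gamma)$ is our Courant condition.

\begin{proposition}\label{prop:modes}
Let $\gamma$ be Delaunay and $0<N<N_0(\gamma)$.
\begin{enumerate}
\item[(i)] The kernel of $Q_{\gb}$ is $\im\iota$.
\item[(ii)] Let $\zeta=(k,\tau)\notin2\pi\Z^4$ with $k$ real and $\tau$ complex, and suppose that $\ker H_{\gb}(\zeta)\ne\im D(\zeta)$. Then $\tau$ is real, $\sin\tau\ne0$, and $\partial_\tau H_{\gb}(\zeta)$ is definite on $\ker H_{\gb}(\zeta)/\im D(\zeta)$.
\item[(iii)] For every $k$, one step of the scheme~\eqref{scheme}, linearized at $\gb$, is uniquely solvable.
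\end{enumerate}
\end{proposition}

\begin{proof}
(i) Let $Q_{\gb}u=0$. After subtracting a constant tensor, $u$ is temporal. By~\eqref{eq2} and Lemma~\ref{lem:potential}, $u^n$ is a constant tensor, which we also subtract. Now $Ab=0$, which for $k=0$ means that $b$ is odd. By~\eqref{eq1}, $b$ is $m$-orthogonal to the odd vectors, and by central symmetry it is $m$-orthogonal to the even ones. So $b$ is linear, and $u$ is a constant tensor with only mixed space-time components.

(ii) Put $Z=e^{i\tau}$, and let $u\in\ker H_{\gb}(\zeta)$.

Suppose first that $Z=1$, so that $k\ne0$. We make $u$ temporal by adding a gauge mode with $\xi$ proportional to $n\,e^{ik\cdot x}dt$. Then $u^n$ is independent of $n$ and $b^n=b+n\alpha d$, where $\alpha$ is a nonzero multiple of the original vertical component. Equation~\eqref{eq2} with $b'=c$, together with~\eqref{eq3}, gives $\alpha\,m(d,c)=0$. So $\alpha=0$.

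By~\eqref{eq2}, $u^n$ now lies in the kernel of $\kappa$. We subtract gauge modes so that $u^n=0$ and $m(b,c)=0$; the latter is possible because $m(d,c)\ne0$. Then $Ab=0$, and~\eqref{eq1} gives $m(b,b)=0$. Thus $b$ is linear, and $Ab=0$ forces $b=0$. So $\ker H_{\gb}(\zeta)=\im D(\zeta)$ when $Z=1$.

Now let $Z\ne1$. We can make $u$ temporal by adding an element of $\im D(\zeta)$. It is then determined by $b=b^0$, because $(Z-1)u^0=Ab$, and it is a gauge mode exactly when $b$ is linear. Equation~\eqref{eq2} becomes
\begin{equation}\label{eigen}
\nu\,m(b,b')=N^2\kappa(Ab,Ab')\quad\text{for all }b',\qquad \nu=2-Z-Z^{-1}\ne0 .
\end{equation}
Taking $b'=d$ gives $m(b,d)=0$, hence $\kappa(Ab,Ac)=0$ by~\eqref{trace}. Taking $b'=c$ then gives $m(b,c)=0$.

If $u$ is not a gauge mode, Lemmas~\ref{lem:kinetic} and~\ref{lem:potential} now show that $m(b,b)>0$ and $\kappa(Ab,Ab)\ge0$. Taking $b'=b$, we conclude that $0<\nu\le N^2\Lambda(\gamma)<4$ and $\kappa(Ab,Ab)>0$. So $\tau$ is real and $\sin\tau\ne0$.

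For real $\tau$, the Hermitian form of $H_{\gb}(\zeta)$ on temporal modes is
\[
c_{\gb}\Big(m(b,b)-\frac{N^2\kappa(Ab,Ab)}{2-2\cos\tau}\Big).
\]
On the kernel, the dependence of the coordinates $b$ on $\tau$ does not affect the derivative of this form. The derivative therefore has the sign of $c_{\gb}\sin\tau$.

(iii) The system is square, so it suffices to prove uniqueness. Let $u$ vanish in $\{t\le n\}$ and solve the homogeneous equations of step $n$. The identity $D^TH_{\gb}u=0$ at a vertex of slice $n$ reads $\sum_{a\in\mathcal O}(H_{\gb}u)_a\,a=0$. Since $\mathcal O$ is a basis, the four omitted equations hold as well.

Make $u$ temporal in slab $n$ by displacing slice $n+1$. Equation~\eqref{eq2} then shows that $b^n$ is linear. Hence $u=D\xi$ in slab $n$, with $\xi$ supported on slice $n+1$. The gauge condition gives $\xi(v_\alpha)=0$ for $\alpha=0,\dots,3$, so $\xi=0$.
\end{proof}

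\section{Convergence}\label{sec:convergence}

Let $\mathcal U_0$ be the set of constant metrics $-N^2dt^2+\gamma$ such that $\gamma$ is Delaunay and
\[
\varepsilon\max_i\gamma(e_i,e_i)^{1/2}<N<N_0(\gamma).
\]
The first inequality says that the vectors $v_\alpha$ are timelike.

\begin{theorem}\label{thm:conv}
There is an open set $\mathcal U\supset\mathcal U_0$ of constant Lorentzian metrics with the following property. Let $g$ be a smooth solution of $G(g)=0$ on a neighborhood of $\mathbb T^3\times[0,T]$, with values in $\mathcal U$. Choose the gauge data and the number $r$ in one of two ways:
\[
F=Bz^g\ \text{ and }\ r=2,\qquad\text{or}\qquad F_\alpha=g(v_\alpha,v_\alpha)\ \text{ and }\ r=1 .
\]
Then there are constants $C,c_0,h_0>0$ and initial lengths $z^{\rm in}=z^g+O(h^r)$, determined by finitely many derivatives of $g$ at $t=0$, such that the following holds. For $h\le h_0$ and any initial lengths within $h^8$ of $z^{\rm in}$, the scheme~\eqref{scheme} has a solution $z$ in $\{0\le t\le T\}$ with
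\begin{equation}\label{conv}
\max_e|z_e-z^g_e|\le Ch^r .
\end{equation}
It is the only solution with $\max_e|z_e-z^g_e|\le c_0$. At every step, the four omitted Regge equations satisfy $|E_e(z)|\le Ch^{r+2}$.
\end{theorem}

In particular $\|g_h-g\|_{L^\infty}=O(h)$, which is the best possible rate for piecewise constant metrics. The bound on the omitted equations should be compared with the residual of the interpolant, which is $h^2\mathcal R(g)$ to leading order.

\begin{remark}
Suppose that $g=-N^2dt^2+\gamma_t$ is a smooth vacuum metric and that $\gamma_t$ is Delaunay at every point of the slab. Rescaling $t$, which amounts to choosing the Courant number, makes $N<N_0(\gamma_t)$. For small $\varepsilon$ the values of $g$ then lie in $\mathcal U_0$. So the Delaunay condition is the only restriction on such a solution.

For example, consider a diagonal metric $\sum_ia_i^2dy_i^2$, as in the Kasner and polarized Gowdy spacetimes. With the lattice basis $(-1,1,1)$, $(1,-1,1)$, $(1,1,-1)$, it is Delaunay whenever $a_1^2,a_2^2,a_3^2$ satisfy the strict triangle inequalities.
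\end{remark}

\subsection{A symmetrizer}

We use frequencies $\zeta=(k_1,k_2,k_3,k_4-i\eta)$ with $k_j$ real and $\eta\ge0$. Put
\[
\rho=\Big(\eta^2+\sum_{j=1}^44\sin^2(k_j/2)\Big)^{1/2},\qquad s=\eta/\rho,\qquad Z=e^{i\zeta_4}.
\]
Let $X$ be the space $(\R/2\pi\Z)^4\times[0,\infty)$ with the origin replaced by the hemisphere of directions $\hat\zeta=\lim\zeta/\rho$.

Let $W$ be a complement of $\im\iota$ in $\R^{15}$. Define $J(\sigma,w)=\iota\sigma+\rho w$ for $w\in W$, and set
\[
\widetilde H=\rho^{-2}J^TH_{\gb}(\zeta)J,\qquad \widetilde B=B(\zeta)J,\qquad \widetilde D=\rho^{-1}J^{-1}D(\zeta),\qquad M=\begin{pmatrix}\widetilde H\\ \widetilde B\end{pmatrix}.
\]
By Lemma~\ref{lem:low} and the formula for $D$, these matrices extend smoothly to $X$. The matrix $\widetilde D$ is injective, and $\widetilde H\widetilde D=0$. Where $\rho=0$, the same lemma gives
\begin{equation}\label{limit}
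\widetilde H=Y(-\hat\zeta)^T\begin{pmatrix}\mathcal G'_{\gb}(\hat\zeta)&0\\0&Q_{\gb}|_W\end{pmatrix}Y(\hat\zeta).
\end{equation}
Here $Y$ is a unipotent matrix, affine in $\hat\zeta$, which accounts for the difference between $\iota$ and $\iota(\zeta)$. Finally,
\begin{equation}\label{ghost}
(\widetilde B\widetilde D\xi)_\alpha=2Z\,\frac{\beta_\alpha}{\rho}\,\xi(v_\alpha),\qquad \beta_0=1-Z^{-1},\qquad \beta_j=1-Z^{-1}(1-\varepsilon+\varepsilon e^{-ik_j}).
\end{equation}

\begin{lemma}\label{lem:symmetrizer}
Near every point of $\mathcal U_0\times X$ there is a smooth matrix function $R(\gb,\zeta)$, defined for all nearby Lorentzian metrics $\gb$, such that the Hermitian part of $RM$ satisfies $\re(RM)\ge sI$.
\end{lemma}

\begin{proof}
It suffices to obtain the inequality up to a positive constant. There are two cases.

Suppose that $\ker\widetilde H=\im\widetilde D$ at the given point. Nearby, decompose a vector as $U=\widetilde D\xi+U'$ with $U'$ in a fixed complement. Since $\widetilde H$ is injective on that complement, $U'$ is a smooth linear function of $\widetilde HU$. By~\eqref{ghost}, the numbers $\rho^{-1}\beta_\alpha\xi(v_\alpha)$ are then smooth linear functions of $MU$. We can therefore choose $R$ so that
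\[
U^*RMU=|U'|^2+\sum_\alpha\rho^{-1}\beta_\alpha|\xi(v_\alpha)|^2 .
\]
The claim follows from $\re\beta_\alpha\ge1-e^{-\eta}$.

Suppose instead that $\ker\widetilde H\ne\im\widetilde D$. The matrix $\widetilde H$ is Hermitian where $s=0$, so $\re(i\widetilde H)=sH'$ with $H'$ smooth. Where $s=0$, we have $H'=\rho^{-1}J^T(\partial_\tau H_{\gb})J$. We claim that at the given point $s=0$, the matrix $\widetilde B\widetilde D$ is invertible, and $H'$ is definite on $\ker\widetilde H/\im\widetilde D$.

If $\rho>0$, this follows from Proposition~\ref{prop:modes}(ii), because no $\beta_\alpha$ vanishes when $|Z|=1$ and $Z\ne1$.

If $\rho=0$, we use~\eqref{limit} and Proposition~\ref{prop:modes}(i). The kernel of the Einstein symbol consists of gauge modes unless $\gb^{-1}(\hat\zeta,\hat\zeta)=0$, and this equation forces $\hat\zeta$ to be real. For real null $\hat\zeta$, the kernel modulo gauge is represented by the spatial, transverse, trace-free tensors $\sigma$. On these, the $\tau$-derivative of the symbol is a nonzero multiple of $|\sigma|^2\gb^{-1}(\hat\zeta,dt)$, which is definite. Moreover $\beta_\alpha/\rho=i\hat\zeta(v_\alpha)\ne0$, because $v_\alpha$ is timelike. This proves the claim.

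It follows that $H'$ is definite on $\ker M$. For a suitable sign and a large constant $C_1$, the matrix $\pm H'+C_1M^*M$ is therefore positive definite near the given point. Choose $R$ so that $RM=\pm i\widetilde H+C_1M^*M$. Since $0\le s\le1$, we get $\re(RM)\ge s(\pm H'+C_1M^*M)$.
\end{proof}

We can now define $\mathcal U$. Parts (i) and (iii) of Proposition~\ref{prop:modes} persist near any metric in $\mathcal U_0$. Part (iii) bounds the growth of a solution per step, so $M$ is injective for large $\eta$, locally uniformly in $\gb$. There a multiple of $M^*$ serves as $R$. The rest of $X$ is compact.

Hence $\mathcal U_0$ has an open neighborhood $\mathcal U$, consisting of regular metrics with spacelike slices, on which Proposition~\ref{prop:modes}(i), Proposition~\ref{prop:modes}(iii), and Lemma~\ref{lem:symmetrizer} remain true. The inequality $\re(RM)\ge sI$ is preserved by convex combinations, so a partition of unity gives a single smooth $R$ on $\mathcal U\times X$.

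\subsection{Stability of the linearized scheme}

Let $\gt$ and $w$ be smooth in $(x,h)$ on a neighborhood of the slab, with $\gt$ taking values in a compact subset of $\mathcal U$. Put $\zt=z^{\gt}+h^2w$ and $H=E'(\zt)$. For lattice functions we use the norm $\|u\|=(h^4\sum|u|^2)^{1/2}$.

\begin{proposition}\label{prop:stable}
For small $h$, each step of the linear scheme $PHu=f$, $Bu=f'$ is invertible, uniformly in $h$. The solution in $\{0\le t\le T\}$ with zero initial lengths satisfies
\[
\|u\|\le C\big(h^{-2}\|f\|+h^{-1}\|f'\|\big).
\]
\end{proposition}

The factor $h^{-2}$ is a normalization, since it is $h^{-2}E$ that approximates a differential operator.

\begin{proof}
We extend the coefficients to all times by composing them with a smooth function of $t$ that is the identity on $[0,T]$ and locally constant outside a slightly larger interval.

The operator to be inverted in one step has a smooth invertible symbol, by Proposition~\ref{prop:modes}(iii). Quantizing the inverse symbol inverts it up to $O(h)$, which proves the first assertion. Solutions thus grow by at most a fixed factor per step. We fix $\eta_1$ with $e^{\eta_1}$ larger than that factor.

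\emph{Step 1: symbolic calculus.} Let $\Gamma h\le\eta\le\eta_1$, where the constant $\Gamma\ge1$ will be taken large. Regarding $\rho$ as a Fourier multiplier, define
\[
\|u\|_j=\|\rho^je^{-\eta t/h}u\| .
\]
Conjugation by the weight replaces real frequencies by $\zeta$. Say that a symbol has order $j$ if its derivatives $\partial_x^\alpha\partial_k^\beta$ are $O(\rho^{j-|\beta|})$. Smooth functions of $(\gt(x),\zeta)\in\mathcal U\times X$ have order $0$.

These symbols belong to the Weyl--H\"ormander calculus for the metric $|dx|^2+\rho^{-2}|dk|^2$, with $k/h$ the variable dual to $x$. The function $\rho/h$ is at least $1$ and is uniformly Lipschitz in $k/h$, so the constants of the calculus do not depend on $h$, $\eta$, or $\Gamma$. We use three facts from~\cite[Sections 18.5 and 18.6]{hormander}:
\begin{itemize}
\item Operators of order $0$ are bounded.
\item Composition corresponds to the product of symbols, up to $h$ times an operator of one order lower.
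\item If a matrix symbol of order $1$ has nonnegative Hermitian part, then the Hermitian part of its operator is at least $-Ch$. This is the sharp G\aa rding inequality.
\end{itemize}
Our symbols are periodic in $k$, so the operators are rapidly convergent sums of lattice shifts with smooth coefficients. The resulting inequalities pass from $L^2(\R^4)$ to periodic lattice functions by testing with functions that concentrate near the lattice and are cut off after many spatial periods.

\emph{Step 2: all fifteen equations control $u$.} By Taylor expansion,
\[
H=\Op(H_{\gt(x)})+h\Op(H_1)+O(h^2)
\]
in operator norm, where $H_1(x,\zeta)$ is a trigonometric polynomial in $\zeta$. For constant $\sigma$, differentiating the expansion of Lemma~\ref{lem:expansion} gives $Hz^\sigma=O(h^2)$. So we may take $H_1(x,0)\iota=0$, and then $\rho^{-1}J^TH_1J$ has order $0$. Since $h^2/\rho\le h$, it follows that
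\[
\rho^{-1}J^THJ=\Op(\rho\widetilde H)+O(h).
\]
Write $e^{-\eta t/h}u=JU$. Then
\[
\|\Op(\rho M)U\|\le C\big(\|Hu\|_{-1}+\|Bu\|_1+h\|U\|\big).
\]
On the other hand, $\re(\rho RM)\ge\eta I$, so the sharp G\aa rding inequality gives
\[
\re\big(\Op(R)\Op(\rho M)U,\,U\big)\ge(\eta-Ch)\|U\|^2 .
\]
For large $\Gamma$ we conclude that
\begin{equation}\label{full}
\eta\|u\|_0\le C\big(\|Hu\|_{-1}+\|Bu\|_1\big).
\end{equation}

\emph{Step 3: the omitted equations.} Write $Hu=f+\psi$, where $f=PHu$ and $\psi$ has only components in $\mathcal O$. We have
\[
(D^T\psi)(x)=-2\sum_{a\in\mathcal O}\big(\psi_a(x)-\psi_a(x-ha)\big)\,a .
\]
The vectors $a\in\mathcal O$ form a basis, and each has time component $1$, so that $|1-e^{-i\zeta\cdot a}|\ge1-e^{-\eta}$. Hence $\eta\|\psi\|_{-1}\le C\|D^T\psi\|_{-1}$. For large $\Gamma$, the same bound holds with $\widehat D$ in place of $D$.

Since $H$ is symmetric, Lemma~\ref{lem:bianchi} and duality give $\|\widehat D^THu\|_{-1}\le Ch^2\|u\|_0$. We also have $\|\widehat D^Tf\|_{-1}\le C\|f\|_0$ and $\eta\|f\|_{-1}\le\|f\|_0$. Therefore
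\[
\eta\|Hu\|_{-1}\le C\big(\|f\|_0+h^2\|u\|_0\big).
\]
We insert this in~\eqref{full}. Because $\eta^2\ge\Gamma^2h^2$, the term $h^2\|u\|_0$ can be absorbed, and
\begin{equation}\label{weighted}
\eta^2\|u\|_0\le C\big(\|PHu\|_0+\eta\|Bu\|_0\big)\qquad\text{whenever }\|u\|_0<\infty .
\end{equation}

\emph{Step 4: the forward solution.} Let $L_\eta$ be the conjugate of $L=(PH,B)$ by the weight. For fixed $h$, it is a continuous family of bounded operators on $\ell^2$. It is bounded below for $\Gamma h\le\eta\le\eta_1$ by~\eqref{weighted}, and for $\eta=\eta_1$ it is inverted by stepping forward in time. By the method of continuity, it is invertible on the whole interval.

For finitely supported data, the value of $e^{\eta t/h}L_\eta^{-1}e^{-\eta t/h}(f,f')$ at any edge is holomorphic in $\eta$. It does not depend on the imaginary part of $\eta$, so it is constant. Hence the forward solution satisfies~\eqref{weighted} with $\eta=\Gamma h$. The weight $e^{-\Gamma t}$ is bounded above and below on $[0,T]$, and the estimate follows.
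\end{proof}

\subsection{An approximate solution}

\begin{lemma}\label{lem:approx}
Under the hypotheses of Theorem~\ref{thm:conv}, there are smooth fields $\gt=g+O(h^r)$, $w$, and $\psi=O(h^r)$, polynomial in $h$, such that $P\psi=0$ and $\zt=z^{\gt}+h^2w$ satisfies
\[
E(\zt)=h^2\psi+O(h^8),\qquad B\zt=F+O(h^8).
\]
Each derivative of these fields at $t=0$ is determined by finitely many derivatives of $g$ there.
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:modes}(i), $Q_g$ maps $W$ isomorphically onto $\ker\iota^T$. Since $\iota^T\mathcal R(g)=\mathcal G(g)=0$, there is a unique $W$-valued function $w_0$ with $Q_gw_0+\mathcal R(g)=0$. Start with $(\gt,w,\psi)=(g,w_0,0)$. By Lemma~\ref{lem:expansion}, the two residuals $h^{-2}E(\zt)-\psi$ and $B\zt-F$ are smooth in $(x,h)$ and are $O(h^r)$.

Suppose that the residuals are $h^jf+O(h^{j+1})$ and $h^jf'+O(h^{j+1})$ for some $j\ge r$. We add $h^j(\sigma,w',\psi')$ to $(\gt,w,\psi)$. The leading terms cancel for a unique $W$-valued $w'$ provided that
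\begin{equation}\label{correction}
\mathcal G'(g)\sigma=\sum_{a\in\mathcal O}\psi'_a\,a\otimes a-\iota^Tf,\qquad \sigma(v_\alpha,v_\alpha)=-f'_\alpha .
\end{equation}
We solve this system in three stages.

First, we require the right-hand side of the first equation to be divergence-free. Since $\mathcal O$ is a basis, this is a linear hyperbolic system for $\psi'$ with diagonal principal part $a\cdot\partial\psi'_a$. We choose its initial values so that the contraction of the right-hand side with $dt$ vanishes at $t=0$. This is possible because $dt(a)=1$ for all $a\in\mathcal O$.

Second, zero Cauchy data now satisfy the linearized constraints. We solve the linearized Einstein equation with these data in harmonic gauge, where it is a system of wave equations. The harmonic gauge condition propagates because the source is divergence-free.

Third, we add to $\sigma$ a Lie derivative of $g$, which does not affect the first equation because $G(g)=0$. The second equation becomes a linear system for the generating covector field $\xi$, with diagonal principal part $2v_\alpha\cdot\partial(\xi(v_\alpha))$. We solve it with zero initial values.

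All three problems are linear and hyperbolic, so they have smooth solutions on a slab slightly larger than $\mathbb T^3\times[0,T]$. Their jets at $t=0$ are obtained by differentiating the equations. Finitely many repetitions prove the lemma.
\end{proof}

\subsection{Completing the proof}

\begin{proof}[Proof of Theorem~\ref{thm:conv}]
Let $\zt$ be given by Lemma~\ref{lem:approx}. Define $z^{\rm in}$ by replacing $\gt$ and $w$ with their Taylor polynomials of degree $8$ in $t$. The given initial lengths are then $\zt+u_0$ with $u_0=O(h^8)$. We extend $u_0$ by zero and seek $z=\zt+u_0+u$, where $u$ has zero initial lengths. The scheme becomes
\[
PHu=-P\big(E(\zt+u_0+u)-Hu\big),\qquad Bu=F-B(\zt+u_0).
\]
By Proposition~\ref{prop:stable}, this is a fixed point equation $u=\Phi(u)$ with $\|\Phi(0)\|\le C_2h^6$.

On the ball $\|u\|\le2C_2h^6$ we have $\max|u|\le h^{-2}\|u\|\le2C_2h^4$. The right-hand side of the first equation therefore has Lipschitz constant $O(h^4)$ there, and $\Phi$ has Lipschitz constant $O(h^2)$. For small $h$ it is a contraction of the ball into itself.

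The resulting solution satisfies $\max|z-\zt|\le Ch^4$. This gives~\eqref{conv}, and also
\[
E(z)=h^2\psi+O(h^4)=O(h^{r+2}).
\]

Finally, suppose that two solutions within $c_0$ of $z^g$ agree up to slice $n$. Their difference on the next slab solves a homogeneous linear system whose matrix is within $O(c_0+h)$ of the step operator in Proposition~\ref{prop:stable}. For small $c_0$ and $h$ this matrix is invertible, so the two solutions agree by induction.
\end{proof}

\section{An unstable example}\label{sec:example}

Consider the spatial metrics
\[
\gamma_p=\sum_{i=1}^3dx_i^2+p\sum_{1\le i<j\le3}(dx_i-dx_j)^2,\qquad p>-\tfrac13 .
\]
They are Delaunay exactly when $p>0$. The value $p=1$ gives the body-centered cubic lattice, and $p=0$ gives the cubic lattice.

\begin{proposition}\label{prop:unstable}
Let $-\frac13<p<0$, and let $\gb=-N^2dt^2+\gamma_p$ be regular. Then all fifteen linearized Regge equations have a common solution that is constant in space, is not a gauge mode, and is proportional to $Z^{t/h}$. Here $Z>1$ is given by
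\[
2-Z-Z^{-1}=\frac{4N^2(1+3p)^2}{3p(1+p)^2}.
\]
\end{proposition}

\begin{proof}
The derivation of~\eqref{trace}--\eqref{eigen} did not use the Delaunay condition, and a solution of~\eqref{eigen} yields a solution of~\eqref{eq1}--\eqref{eq3}. We solve~\eqref{eigen} with $k=0$.

By~\eqref{zonotope}, the form $-m$ is a linear combination of mixed volumes with six segments. Each of these is the area form of a hexagonal projection. Explicitly, for real $b$,
\[
m(b,b)=\sum_{0\le i<j\le3}p_{ij}\sum_{l\bmod6}\big(b_l^2-2b_lb_{l+1}\big),
\]
where $l$ runs cyclically through the six neighbors of the origin in the plane $x_i=x_j$.

By symmetry, it suffices to solve~\eqref{eigen} among the vectors that take the value $\alpha$ at $\pm e_i$, the value $\beta$ at $\pm(e_i+e_j)$, and the value $\alpha+\beta+\delta$ at $\pm(1,1,1)$. For these, the formula above and Lemma~\ref{lem:potential} give
\[
m(b,b)=6\big(p\delta^2+\beta^2-4(1+p)\alpha\beta\big),\qquad \kappa(Ab,Ab)=8\,\ell(b)^2,\qquad \ell(b)=\delta+4\alpha-2\beta .
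\]
Let $b$ be the vector with $m(b,\cdot)=\ell$. Then
\[
\ell(b)=\frac16\Big(\frac1p+\frac{4+8p}{(1+p)^2}\Big)=\frac{(1+3p)^2}{6p(1+p)^2},
\]
and $b$ solves~\eqref{eigen} with $\nu=8N^2\ell(b)$. Since $\nu<0$, the equation $2-Z-Z^{-1}=\nu$ has a root $Z>1$. Since $\ell(b)\ne0$, the mode has nonzero angle defects.
\end{proof}

No gauge condition and no reduction of the time step removes this instability. Along the family $\gamma_p$, the Delaunay condition is thus the exact threshold, and the cubic lattice lies on it.

\end{document}
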